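# Optimal Coresets for $\ell_p$ Regression in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $0<p<2$. We give a randomized polynomial-time algorithm that, given $A\in\mathbb R^{n\times d}$ and $\epsilon>0$, selects and reweights $O(d/\epsilon^2)$ rows of $A$ so that $\|Ax\|_p^p$ is preserved within a factor $1\pm\epsilon$ for every $x$. This size is optimal for $\epsilon>d^{-1/2}$. For $p=1$, Reis and Rothvoss recently proved that such sparsifiers exist, but their construction takes exponential time, and the known polynomial-time algorithms lose a factor $\log d$. Our algorithm yields optimal coresets for $\ell_p$ regression and optimal approximations of zonotopes. It also solves $\ell_1$ regression to within $1+\epsilon$ after reading $O(d/\epsilon^2)$ entries of the target vector, which matches the known lower bound. The main tool is an efficiently samplable distribution of test vectors that controls the error of a reweighting on the whole column space.

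## 1 Introduction

When a regression problem has far more constraints than variables, one would like to replace the constraints by a small weighted subset, called a *coreset*. This is useful only if the subset can be found quickly. We study the following setting, where $A_i$ denotes the $i$-th row of $A$.

**Problem 1 ($\ell_p$ regression).** Given $A\in\mathbb R^{n\times d}$ and $b\in\mathbb R^n$, find a vector attaining $\mathcal Z=\min_x\|Ax-b\|_p$.

**Definition 2 ($\ell_p$ sparsifier).** An *$\epsilon$-sparsifier* of $A$ is a vector $w\in[0,\infty)^n$ such that
$$(1-\epsilon)\|Ax\|_p^p\le\sum_iw_i|A_ix|^p\le(1+\epsilon)\|Ax\|_p^p\qquad\text{for all }x\in\mathbb R^d.$$
Its *size* is the number of nonzero weights.

A sparsifier of $[A\ b]$ is a coreset for Problem 1. Dasgupta, Drineas, Harb, Kumar and Mahoney [DDH+09] asked whether small coresets exist and whether they can be computed efficiently. They answered both questions with size $\mathrm{poly}(d/\epsilon)$.

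At the optimal size, only the first question has been settled. For $1\le p<2$, size $O(d/\epsilon^2)$ is now known to be possible [RR26, DK26a]. The efficient algorithms rest on independent sampling, which needs $\Omega(d\log d)$ rows even when $A$ consists of many copies of the identity. For $p=1$, the construction of [RR26] takes time $2^n$ times a polynomial. Its authors point out that the underlying test, containment of zonotopes, is coNP-complete. Finding a polynomial-time construction is recorded as an open problem in [ERRS26]. We solve this problem.

### 1.1 Our contributions

**Summary of results.** For every fixed $0<p<2$, we compute an $\epsilon$-sparsifier of size $O(d/\epsilon^2)$ in randomized polynomial time (Theorem 8). A sparsifier of the signed incidence matrix of a graph is a cut sparsifier. Hence the lower bound of [AKW14] shows that this size is optimal for $\epsilon>d^{-1/2}$. For $1\le p<2$, the running time can be reduced to $\tilde O(\mathrm{nnz}(A)+\mathrm{poly}(d/\epsilon))$.

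For $p=1$, weights computed from $A$ alone give a $(1+\epsilon)$-approximation to Problem 1 for any fixed $b$ (Theorem 11). This removes the logarithmic factor from the query bounds of [CD21, PPP21] and matches their lower bound $\Omega(d/\epsilon^2)$.

The algorithm is Monte Carlo, and the degree of its running time is large. We do not treat $p>2$.

**Overview of our methods.** Each round multiplies the weights by $1+s_i$, where $s\in[-1,1]^n$ has a constant fraction of its entries equal to $-1$. We need
$$\Big|\sum_is_i|A_ix|^p\Big|\le C\sqrt{d/n}\,\|Ax\|_p^p\qquad\text{for all }x.$$
The algorithm never checks this inequality. Instead, it starts a branching process from each row, and the process outputs a random *test vector*. The inequality holds as soon as $s$ has subgaussian correlation with the test vectors from every row (Theorem 7). These are $n$ convex conditions, and they can be enforced from polynomially many samples.

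To prove Theorem 7, we interpolate a vector of the column space from $O(d)$ random rows and round the coefficients to coarser and coarser grids. Each rounding error has independent signs. It therefore splits into nearly disjoint pieces, one for each well-connected set of coefficients. A count of spanning trees shows that the branching process produces every such piece with sufficient probability. This probability does not involve the cost of locating the piece among all rows, which is where the factor $\log d$ is saved.

### 1.2 Related work

Sparsifiers of size $d\,\mathrm{polylog}(d)$ go back to Bourgain, Lindenstrauss and Milman [BLM89] and Talagrand [Tal90]. Cohen and Peng [CP15] gave fast algorithms based on Lewis weights. For $p=2$, Batson, Spielman and Srivastava [BSS12] construct size $O(d/\epsilon^2)$ in polynomial time.

Existence at size $O(d/\epsilon^2)$ was proved by Reis and Rothvoss [RR26] for $p=1$, by Dai and Kosov [DK26a] for $1<p<2$, and by Basu et al. [BBC+26] for sums of seminorms. For $p<1$, Dai and Kosov [DK26b] obtain size $O(d\epsilon^{-2/p}\log^{1/p}(2/\epsilon))$, which our bound improves. For $p>2$, Pellegrino and Teixeira [PT26] obtain size $O_\epsilon(d^{p/2})$. To our knowledge, none of these results for $p\ne2$ comes with a polynomial-time algorithm.

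The last two papers are the closest to ours in technique. Both approximate a function of $Ax$ by localized pieces and count the pieces. Multiscale rounding of odd coefficients appears in [DK26b], and truncation of partial sums between layers appears in [PT26]. Both papers define locality through graphs of bounded degree, which in [DK26b] come from a theorem of Kadison–Singer type. We use weighted overlaps and a branching process instead.

We also use several older ideas. Bilu and Linial [BL06] removed a logarithm by restricting attention to connected witnesses. Splitting a graph along light cuts is due to Benczúr and Karger [BK96]. The volume sampling distribution and its basic identities are from Dereziński, Warmuth and Hsu [DWH19]. The outer loop of repeated partial coloring is as in [RR26].

## 2 Preliminaries

Fix $0<p<2$ and put
$$\gamma=\tfrac12\min\{p,2-p\},\qquad\psi(t)=\min\{|t|^{2-\gamma},|t|^\gamma\}.$$
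We write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on $p$. Running times count operations on real numbers and draws from explicit one-dimensional distributions.

We discard zero rows and pass to a basis of the column space, so that $A$ has rank $d$. For positive numbers $\mu_i$, let
$$H=\sum_i\mu_i^{1-2/p}A_i^TA_i,\qquad u_i=\mu_i^{-1/p}H^{-1/2}A_i^T.$$
The *Lewis weights* are the $\mu_i$ for which every $u_i$ is a unit vector. The iteration of [CP15], which contracts for $0<p<4$, approximates them within a constant factor in polynomial time. After multiplying the approximations by a constant, we have
$$\sum_i\mu_iu_iu_i^T=I,\qquad|u_i|\le1,\qquad d\le D:=\sum_i\mu_i\lesssim d.\tag{1}$$
Here $|u|$ and $u\cdot x$ are the Euclidean norm and inner product.

Let $X=\{(u_i\cdot x)_{i\le n}:x\in\mathbb R^d\}$. For every $x$ there is $y\in X$ with $A_ix=\mu_i^{1/p}y_i$ for all $i$. We regard vectors in $\mathbb R^n$ as functions on the measure space $([n],\mu)$, and write
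$$\int f=\sum_i\mu_if_i,\qquad\langle f,g\rangle=\int fg,\qquad\|f\|^2=\int f^2.$$
Proofs omitted from the text are in the Appendix.

## 3 Main technical ingredients

Throughout this section, $\mu$ and the $u_i$ satisfy (1).

### 3.1 Interpolation from a volume sample

For a sequence of rows $J=(j_1,\dots,j_k)$, write $f_J=(f_{j_1},\dots,f_{j_k})$. The $t$-th column of a matrix $B$ is $B_{\star t}$.

**Lemma 3.** Let $k=d+\lceil D\rceil$. In polynomial time one can draw a random $J\in[n]^k$, called a *volume sample*, and compute from it a matrix $B\in\mathbb R^{n\times k}$ and a set of *regular* rows, such that the following hold.

(a) Each row is regular with probability at least $63/64$. If $i$ is regular, then $\sum_tB_{it}^2\le64$ and $(By_J)_i=y_i$ for all $y\in X$. The other rows of $B$ are zero.

(b) For every $f\ge0$, $\ \mathbb E\sum_tf_{j_t}\le4\int f$.

(c) For every $f$, $\ \mathbb E\|Bf_J\|^2\lesssim\|f\|^2$ and $\mathbb E\sum_tf_{j_t}^2\|B_{\star t}\|^2\lesssim\|f\|^2$.

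### 3.2 Generators

We measure the complexity of an object by the probability of producing it from a row on which it lives.

**Definition 4.** An *item* $\alpha$ is a finite record that determines a vector $v_\alpha\in\mathbb R^n$ and a *profile* $q_\alpha\in[0,\infty)^n$. A *generator* $\Gamma$ is a randomized procedure that takes a row $i$ and either returns an item or aborts. The *length* of $\alpha$ with respect to $\Gamma$ is the least $\operatorname{len}\alpha\in[0,\infty]$ such that
$$\Pr[\Gamma(i)=\alpha]\ge q_\alpha(i)\,e^{-\operatorname{len}\alpha}\qquad\text{for all }i.$$
A *family* $\mathcal F$ is a finite set of items. We put
$$\operatorname{len}\mathcal F=\sum_{\alpha\in\mathcal F}\operatorname{len}\alpha,\qquad\operatorname{vol}\mathcal F=\sum_{\alpha\in\mathcal F}\int q_\alpha,\qquad\operatorname{sum}\mathcal F=\sum_{\alpha\in\mathcal F}v_\alpha.$$

An item built from other items records them and the generators they came from. Items built from disjoint nonempty sets are therefore distinct, even if their vectors agree.

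Given $\Gamma$ and $M\ge2$, define a generator $\Gamma^M$ by the following branching process.

- On input $i$, the root item is $\Gamma(i)$.
- Each item $\alpha$ has a Poisson number of children, with mean $\frac1M\int q_\alpha$.
- Each child is $\Gamma(i')$, for an independent row $i'$ drawn with probability proportional to $\mu_{i'}q_\alpha(i')$.
- Before every call to $\Gamma$, a fair coin is tossed, and tails aborts.

The output is the set $C$ of all items produced, with $v_C=\sum_{\alpha\in C}v_\alpha$ and $q_C=\sum_{\alpha\in C}q_\alpha$.

We will nest this construction. An abort at any depth ends the entire computation. The total number of coin tosses in a run is thus dominated by a geometric random variable, however deep the nesting is.

**Lemma 5 (Grouping).** Every family $\mathcal F$ of $r$ items of $\Gamma$ has a partition into *groups* $C$, depending only on the profiles, such that
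$$\sum_{C\ne C'}\langle q_C,q_{C'}\rangle\le\frac{2r}M,\qquad\sum_C\operatorname{len}C\le\operatorname{len}\mathcal F+4r\ln M+\frac{\operatorname{vol}\mathcal F}M.$$
The lengths of the groups are taken with respect to $\Gamma^M$.

*Proof.* Give the pair $\{\alpha,\beta\}$ the weight $\langle q_\alpha,q_\beta\rangle$. Start with one part. As long as some part has a cut of weight less than $1/M$, split it along that cut. There are fewer than $r$ splits, which proves the first inequality.

Let $C$ be a final part with $c$ items. Let $T(C)$ be the sum, over its spanning trees, of the product of the edge weights. Given a spanning forest of $C$ with $t\ge2$ components, the edges between different components have total weight at least $t/(2M)$. Building trees one edge at a time gives
$$(c-1)!\,T(C)\ge\prod_{t=2}^c\frac t{2M},\qquad\text{so}\qquad T(C)\ge(2M)^{1-c}.$$

By Poisson thinning, the probability that the children of $\alpha$ are exactly the distinct items $\beta_1,\dots,\beta_l$, with no abort, is at least
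$$e^{-\int q_\alpha/M}\prod_{j=1}^l\frac{\langle q_\alpha,q_{\beta_j}\rangle\,e^{-\operatorname{len}\beta_j}}{2M}.$$
Different rooted spanning trees of $C$ describe disjoint events. Summing over them,
$$\Pr[\Gamma^M(i)=C]\ge\tfrac12\,q_C(i)\,(2M)^{1-c}\,T(C)\prod_{\alpha\in C}e^{-\operatorname{len}\alpha-\int q_\alpha/M}.$$
The second inequality follows because $2\ln(2M)\le4\ln M$. ∎

A *piece* is an item whose profile is the indicator of the support of its vector. For a family $\mathcal F$ of pieces, let $\nu_i$ be the number of pieces that are nonzero at $i$, and define the *overlap* $\operatorname{ov}\mathcal F=\int\nu(\nu-1)$. Then
$$\operatorname{vol}\mathcal F\le\mu\{\operatorname{sum}\mathcal F\ne0\}+\operatorname{ov}\mathcal F.\tag{2}$$

**Lemma 6 (Combination).** Let $\Gamma_1,\dots,\Gamma_R$ generate pieces, let $M\ge2$, and let $F_i:\mathbb R^R\to\mathbb R$ satisfy $F_i(0)=0$ for each row $i$. These data define a generator of pieces with the following property. Given families $\mathcal F_l$ of pieces of $\Gamma_l$, with $r$ pieces in total, there is a family $\mathcal G$ of at most $r$ pieces such that
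$$\operatorname{ov}\mathcal G\le\frac{2r}M,\qquad\operatorname{vol}\mathcal G\le\sum_l\operatorname{vol}\mathcal F_l,$$
$$\operatorname{len}\mathcal G\le\sum_l\Big(\operatorname{len}\mathcal F_l+\frac{\operatorname{vol}\mathcal F_l}M\Big)+r\ln(RM^4).$$
Moreover, outside a set of rows of measure at most $2r/M$,
$$(\operatorname{sum}\mathcal G)_i=F_i\big((\operatorname{sum}\mathcal F_1)_i,\dots,(\operatorname{sum}\mathcal F_R)_i\big).$$

*Proof.* Let $\Gamma$ call a uniformly random $\Gamma_l$ and record $l$. This adds at most $\ln R$ to each length. The new generator runs $\Gamma^M$ and turns the resulting set $C$ into the piece with vector
$$i\mapsto F_i\Big(\sum_{\alpha\in C\text{ from }\Gamma_1}v_\alpha(i),\ \dots,\sum_{\alpha\in C\text{ from }\Gamma_R}v_\alpha(i)\Big).$$
The profile of this piece is at most $q_C$. Let $\mathcal G$ consist of the pieces of the groups given by Lemma 5. The three inequalities follow.

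The final identity holds at every row where at most one $q_C$ is positive. The $q_C$ are integer valued, so the other rows have measure at most $2r/M$. ∎

### 3.3 Test vectors

Call $\phi=(\phi_i)_{i\le n}$ *admissible* if each $\phi_i:\mathbb R\to[0,3]$ is $4$-Lipschitz and vanishes on $[-1,1]$. Write $\phi(y)=(\phi_i(y_i))_i$. The following is our main technical result.

**Theorem 7.** For every admissible $\phi$ there are distributions $\pi_1,\dots,\pi_n$ on $\mathbb R^n$ with the following property. Put
$$\Phi_i(s)=\mathbb E_{h\sim\pi_i}\exp\big(\langle s,h\rangle^2/\|h\|^2\big),$$
with the convention $0/0=0$. Then for every $s\in\mathbb R^n$ and every $y\in X$,
$$|\langle s,\phi(y)\rangle|\lesssim\int\psi(y)+\int_S\Phi(s),\qquad\text{where }S=\{i:\phi_i(y_i)\ne0\}.$$
Given $\mu$, the $u_i$, and a way to evaluate $\phi$, each $\pi_i$ can be sampled in expected polynomial time.

The inequality is deterministic, so it applies even when $s$ is chosen after looking at samples from the $\pi_i$. Note also that $\mu(S)\le\int\psi(y)$, because $|y_i|>1$ on $S$.

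## 4 The sparsification algorithm

### 4.1 Statement of the algorithm and the main theorem

The algorithm uses the distributions of Theorem 7 for the admissible choice
$$\phi_i(t)=\phi^*(t):=\min\{\max\{|t|,1\},2\}^p-1.$$

> **Input:** $A$ and $0<\epsilon<1/2$. Let $C_p$ be a large constant and set $w=(1,\dots,1)$.
>
> While more than $C_pd/\epsilon^2$ weights are nonzero, perform the following round.
>
> 1. Form the matrix with rows $w_i^{1/p}A_i$, for $w_i>0$. Within the round, let $n$ be its number of rows. Compute $\mu$ and $u_i$ for it as in (1).
> 2. Put $\lambda=2D/n$. At least half of the rows have $\mu_i\le\lambda$. Among them choose $N=\lfloor n/4\rfloor$ disjoint pairs $e=(e^+,e^-)$. For $h\in\mathbb R^n$ define $\hat h\in\mathbb R^N$ by
> $$\hat h_e=\frac{\mu_{e^+}h_{e^+}-\mu_{e^-}h_{e^-}}{\sqrt{2\lambda}\,\|h\|}.$$
> 3. For each row $i$, draw $n^{11}$ vectors $h$ from $\pi_i$. Let $K_i$ be the set of $\sigma\in\mathbb R^N$ for which the average of $\exp((\sigma\cdot\hat h)^2/8)$ over these vectors is at most $10^4$.
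> 4. Draw a standard Gaussian $g\in\mathbb R^N$. Let $\sigma$ be the point of $[-1,1]^N\cap\bigcap_iK_i$ nearest to $g$. If fewer than $N/9000$ coordinates of $\sigma$ are $\pm1$, leave the loop.
> 5. Set $s_{e^\pm}=\pm\sigma_e$, and $s_i=0$ on unpaired rows. Replace each $w_i$ by $(1+s_i)w_i$.
>
> **Output:** $w$.

*Figure 1: The sparsification algorithm.*

Step 4 is an explicit convex program of polynomial size. We analyze its exact solution. In an implementation, it suffices to solve it to accuracy $n^{-2}$, round the coordinates within $n^{-2}$ of $\pm1$, and multiply by a random sign to retain symmetry. This adds a negligible relative error $O(n^{-2})$ in each round.

**Theorem 8.** Let $0<p<2$. The algorithm of Figure 1 has the following guarantees.

- **Approximation.** With probability at least $0.99$, the output is an $\epsilon$-sparsifier of $A$ of size at most $C_pd/\epsilon^2$.
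- **Unbiasedness.** Each weight evolves as a martingale, and $\mathbb Ew_i=1$.
- **Running time.** The expected running time is polynomial in $n$ and $d$.

### 4.2 Proof for a single round

The definitions give $|\hat h|\le1$ and $\langle s,h\rangle=\sqrt{2\lambda}\,\|h\|\,(\sigma\cdot\hat h)$. With $\tilde s=s/(4\sqrt\lambda)$, we therefore have
$$\Phi_i(\tilde s)=\mathbb E_{h\sim\pi_i}\exp\big((\sigma\cdot\hat h)^2/8\big).\tag{3}$$

**Lemma 9.** Conditionally on the earlier rounds, the following hold.

(a) The law of $\sigma$ is symmetric, and $\mathbb E\exp((\sigma\cdot v)^2/4)\le\sqrt2$ for every fixed $v$ with $|v|\le1$.

(b) With probability $1-O(1/n)$, at least $N/9000$ coordinates of $\sigma$ are $\pm1$ and $\Phi_i(\tilde s)\le10^4+2$ for all $i$.

Call the round *successful* if the event in (b) occurs.

**Lemma 10.** In a successful round, $\big|\int s|y|^p\big|\lesssim\sqrt\lambda\int|y|^p$ for all $y\in X$.

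*Proof.* Let $\tau$ range over the integer powers of $2$. For every real $t$,
$$|t|^p=\sum_\tau\tau^p\phi^*(t/\tau),\qquad\sum_\tau\tau^p\psi(t/\tau)\lesssim|t|^p.\tag{4}$$
The first sum telescopes. The second splits at $\tau=|t|$ into two geometric series, which converge because $\gamma<p<2-\gamma$.

Apply Theorem 7 to $\tilde s$ and $y/\tau$. Since $\Phi(\tilde s)$ is bounded, we obtain
$$|\langle s,\phi^*(y/\tau)\rangle|\lesssim\sqrt\lambda\int\psi(y/\tau).$$
Multiply by $\tau^p$ and sum over $\tau$. ∎

### 4.3 Proof for all rounds

Let $n_t$ and $\lambda_t$ be the values of $n$ and $\lambda$ in round $t$. Every pair with $\sigma_e=\pm1$ loses a row. So if a further round takes place, $n_{t+1}\le(1-1/45000)\,n_t$. There are thus $O(\log n)$ rounds, each of expected polynomial time. All $n_t$ exceed $C_pd/\epsilon^2$, so in every execution
$$\sum_t\frac1{n_t}\lesssim\frac1{C_p},\qquad\sum_t\sqrt{\lambda_t}\lesssim\frac\epsilon{\sqrt{C_p}},\tag{5}$$
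with implied constants independent of $C_p$.

For large $C_p$, Lemma 9(b) and (5) show that all rounds are successful with probability at least $0.99$. In that case the loop ends with at most $C_pd/\epsilon^2$ rows. By Lemma 10, round $t$ changes $\sum_iw_i|A_ix|^p$ by a factor $1\pm O(\sqrt{\lambda_t})$, for all $x$ at once. By (5), all partial products of these factors lie in $[1-\epsilon,1+\epsilon]$.

Finally, $\sigma$ is symmetric and the test in Step 4 is invariant under $\sigma\mapsto-\sigma$. Each update therefore has conditional mean zero. This proves Theorem 8. ∎

## 5 Extensions

**Coresets and constrained regression.** Apply Theorem 8 to $[A\ b]$. The resulting $O(d/\epsilon^2)$ weighted constraints preserve $\|Ax-b\|_p^p$ for every $x$. Minimizing over any feasible set then gives a $(1+O(\epsilon))$-approximation on that set. For $1\le p<2$, one may first reduce to $\mathrm{poly}(d/\epsilon)$ rows by [CP15]. The coreset is then found in time $\tilde O(\mathrm{nnz}([A\ b])+\mathrm{poly}(d/\epsilon))$.

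**Zonotopes.** The zonotope $Z=\sum_i[-A_i,A_i]$ has support function $\|Ax\|_1$. Theorem 8 therefore finds, in polynomial time, a zonotope $Z'$ with $O(d/\epsilon^2)$ generators and $(1-\epsilon)Z\subseteq Z'\subseteq(1+\epsilon)Z$.

**Regression from few entries of $b$.** For $p=1$, the weights need not depend on the target vector.

**Theorem 11.** Let $p=1$, let $\epsilon$ be sufficiently small, and let $w$ be the output of Figure 1 on $A$. For each fixed $b$, with probability at least $0.97$, the vector $w$ has $O(d/\epsilon^2)$ nonzero entries and every minimizer $\hat x$ of $\sum_iw_i|A_ix-b_i|$ satisfies
$$\|A\hat x-b\|_1\le(1+O(\epsilon))\,\mathcal Z.$$

*Proof.* Let $x^*$ be an optimal solution and $r=b-Ax^*$. Following [CD21, PPP21], consider
$$L_w(x)=\sum_iw_i\big(|A_ix-r_i|-|r_i|\big).$$
In a given round, write $w_iA_ix=\mu_iy_i$ with $y\in X$, and $w_ir_i=\mu_i\beta_i$. The round changes $L_w(x)$ by $\int s\,(|y-\beta|-|\beta|)$. By (4),
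$$|y_i-\beta_i|-|\beta_i|=|y_i|-2\min\{(y_i\operatorname{sgn}\beta_i)_+,|\beta_i|\}=|y_i|-2\sum_\tau\tau\,\phi^\tau_i(y_i/\tau),$$
where $\phi_i^\tau(t)=\phi^*\big(\min\{(t\operatorname{sgn}\beta_i)_+,|\beta_i|/\tau\}\big)$.

Each $\phi^\tau$ is admissible, and $\phi^\tau_i$ vanishes identically unless $|\beta_i|>\tau$. Let $\Phi^\tau$ be the function that Theorem 7 associates with $\phi^\tau$. It is used only in the analysis. By Theorem 7, Lemma 10 and (4), a successful round changes $L_w(x)$ by
$$O\Big(\sqrt\lambda\,\Big(\int|y|+Y\Big)\Big),\qquad Y=\sum_\tau\tau\int_{\{|\beta|>\tau\}}\Phi^\tau(\tilde s).$$
The variable $Y$ does not depend on $x$. By (3) and Lemma 9(a), each $\Phi^\tau_i(\tilde s)$ has conditional expectation at most $2$. So the conditional expectation of $Y$ is at most $4\int|\beta|=4\sum_iw_i|r_i|$.

The sum $\sum_iw_i|r_i|$ is a nonnegative martingale. With probability at least $0.99$ it never exceeds $100\mathcal Z$. By (5), the sum of $\sqrt{\lambda_t}\,Y_t$ over the rounds that start within this bound has expectation $O(\epsilon\mathcal Z)$. Markov's inequality and Section 4.3 now show that, with probability at least $0.97$, all rounds are successful and
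$$|L_w(x)-L_{\mathbf 1}(x)|\lesssim\epsilon\,(\|Ax\|_1+\mathcal Z)\qquad\text{for all }x.$$
Take $x=\hat x-x^*$. Then $L_w(x)\le0$, and hence
$$\|A\hat x-b\|_1-\mathcal Z=L_{\mathbf 1}(x)\lesssim\epsilon\,(\|A\hat x-b\|_1+2\mathcal Z).$$
Rearranging proves the theorem. ∎

## A Gaussian inequalities

Let $g$ be a standard Gaussian vector in $\mathbb R^N$.

**Theorem 12 ([Rot17]).** Let $K\subseteq\mathbb R^N$ be closed, convex and symmetric, with $\Pr[g\in K]\ge e^{-N/500}$. With probability $1-e^{-\Omega(N)}$, the point of $K\cap[-1,1]^N$ nearest to $g$ has at least $N/9000$ coordinates equal to $\pm1$.

**Theorem 13 ([Roy14]).** For closed, convex, symmetric sets $K_i$, we have $\Pr[g\in\bigcap_iK_i]\ge\prod_i\Pr[g\in K_i]$.

We also use Gaussian concentration: if $f$ is $1$-Lipschitz and $\mathbb Ef(g)=0$, then $\mathbb Ee^{tf(g)}\le e^{t^2/2}$ for all $t$. Averaging over a centered Gaussian $t$ of variance $1/2$ gives
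$$\mathbb Ee^{f(g)^2/4}\le\sqrt2.\tag{6}$$

## B Proofs for Section 3

### B.1 Proof of Lemma 3

For $J\in[n]^k$, let $G=\sum_tu_{j_t}u_{j_t}^T$. Draw $J$ with probability
$$P_k(J)=\frac{\det G}{Z_k}\prod_t\mu_{j_t}.$$
By the Cauchy–Binet formula, $\det G$ is the sum of $\det(u_{j_t}:t\in T)^2$ over the $d$-subsets $T$ of $[k]$. Together with (1), this gives $Z_k=\frac{k!}{(k-d)!}D^{k-d}$.

The same expansion describes the law of $J$, as in [DWH19]. A uniformly random set of $d$ positions holds, in random order, a sample of the determinantal process with projection kernel $(\sqrt{\mu_i\mu_j}\,u_i\cdot u_j)_{ij}$. The other positions are independent with law $\mu/D$. Both parts can be sampled in polynomial time.

Row $j$ occurs $\mu_j|u_j|^2+(k-d)\mu_j/D\le4\mu_j$ times in expectation. This proves (b). The same bound holds for $P_{k+1}$.

Let $\ell_i=u_i^TG^{-1}u_i$, and call $i$ regular if $\ell_i\le64$. For regular $i$ put $B_{it}=u_i^TG^{-1}u_{j_t}$. Then $\sum_tB_{it}^2=\ell_i$, and $(By_J)_i=y_i$ for $y\in X$.

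The difference $\det(G+u_iu_i^T)-\det G$ is nonnegative, and it equals $\ell_i\det G$ when $G$ is invertible. Expanding it by Cauchy–Binet gives
$$\mathbb E\ell_i\le\binom k{d-1}\frac{(d-1)!\,|u_i|^2D^{k-d+1}}{Z_k}\le\frac D{k-d+1}\le1.$$
Markov's inequality completes (a).

For (c), let $J'\in[n]^{k+1}$ have an invertible matrix $G'$, defined like $G$. Let $\Pi$ be the orthogonal projection with entries $u_{j_t}^TG'^{-1}u_{j_{t'}}$, and let $\Pi^\circ$ be $\Pi$ with its diagonal set to zero. Both $\Pi$ and its diagonal lie between $0$ and $I$. So $\Pi^\circ$ has operator norm at most $1$.

Suppose that $i$ is regular for $J$ and $J'=(J,i)$. Then $\det G'=(1+\ell_i)\det G$, and the Sherman–Morrison formula gives $B_{it}=(1+\ell_i)\Pi^\circ_{k+1,t}$. Since $Z_{k+1}/Z_k\le k+1$,
$$P_k(J)\,\mu_i\le\frac{k+1}{1+\ell_i}\,P_{k+1}(J').$$
Let $\mathbb E'$ denote expectation under $P_{k+1}$, which is invariant under permuting positions. Then
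$$\mathbb E\|Bf_J\|^2\le65(k+1)\,\mathbb E'(\Pi^\circ f_{J'})_{k+1}^2=65\,\mathbb E'|\Pi^\circ f_{J'}|^2\le65\,\mathbb E'|f_{J'}|^2\le260\|f\|^2.$$
In the same way,
$$\mathbb E\sum_tf_{j_t}^2\|B_{\star t}\|^2\le65\,\mathbb E'\sum_{t,t'}(\Pi^\circ_{t't})^2f_{j_t}^2\le260\|f\|^2.\qquad∎$$

### B.2 Proof of Theorem 7

Fix $y\in X$. Put $\Psi=\int\psi(y)$ and $\kappa=20/\gamma$. For an integer $m\ge8$, write $\theta=2^{-m}$. We will use repeatedly that
$$\mu\{|y|\ge t\}\le\Psi/t^2\qquad(0<t\le1).$$
The families below depend on $y$, but **the generators do not**.

We first approximate $y$ by pieces, then approximate $\phi(y)$, and finally chain over $m$.

**Lemma 14.** Let $J$ be a volume sample. There is a generator of pieces, determined by $m$ and $J$, and a random family $\mathcal F$ of its pieces, such that
$$\mathbb E|\mathcal F|\lesssim\theta^{\gamma-2}\Psi,\qquad\mathbb E\operatorname{len}\mathcal F\lesssim m\theta^{\gamma-2}\Psi,\qquad\mathbb E\operatorname{vol}\mathcal F\lesssim\theta^{-\kappa}\Psi.$$
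Moreover, the numbers $\delta_i=\Pr\big[|(\operatorname{sum}\mathcal F)_i-y_i|>113\,\theta\big]$ satisfy $\mu\{\delta>1/16\}\lesssim\theta^2\Psi$. Expectations and probabilities include the choice of $J$.

*Proof.* Let $\zeta=\theta^{4/\gamma}$. For integers $a\ge0$ put
$$\Delta_a=2^a\theta,\quad\eta_a=4^{-a}\theta,\quad M_a=(2^a/\theta)^\kappa,\quad\rho_a=2^{-\gamma a}\theta^{\gamma-2}\Psi,\quad V_a=64^a\theta^{-10/\gamma}\Psi.$$
Note that $V_a/M_a\le\rho_a$.

**Step 1: rounding the coefficients.** Let $z=(y\mathbf 1_{|y|\ge\zeta})_J$, and put
$$e=B(y_J-z),\qquad W=\sum_{t:z_t\ne0}\|B_{\star t}\|^2.$$
Lemma 3(c) gives
$$\mathbb E\|e\|^2\lesssim\zeta^\gamma\Psi=\theta^4\Psi,\qquad\mathbb EW\lesssim\zeta^{-2}\Psi.\tag{7}$$

Treat the nonzero coordinates of $z$ independently, as follows. Keep $z_t$ with probability $\min\{1,z_t^2/\theta^2\}$, dividing it by this probability, and otherwise set it to zero. Round the result without bias to an adjacent multiple of $\theta$. Call the outcome $z^0$.

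Given $z^a\in(\Delta_a\mathbb Z)^k$, let $O_a$ be the set of $t$ for which $z_t^a/\Delta_a$ is odd. For $t\in O_a$ put $z^{a+1}_t=z^a_t-\xi_t\Delta_a$, with fresh independent uniform signs $\xi_t$. Leave the other coordinates unchanged.

Conditionally on $J$, the coordinate $z^a_t$ has mean $z_t$ and variance at most $2\Delta_a^2$. It never has the sign opposite to $z_t$, so $\mathbb E|z_t^a|=|z_t|$. With $x=|z_t|/\theta$, it follows that
$$\Pr[z_t^a\ne0\mid J]\le\min\{1,x^2,2^{-a}x\}\le\min\{1,x^2\}^{1-\gamma}(2^{-a}x)^\gamma=2^{-\gamma a}\psi(x).$$
In particular, almost surely $z^a=0$ for all large $a$. Since $\psi(x)\le\theta^{\gamma-2}\psi(z_t)$, Lemma 3(b) gives
$$\mathbb E|O_a|\le4\rho_a.\tag{8}$$

Let $y^a=Bz^a$. This vector vanishes on irregular rows, and on regular rows
$$y^a=y-e+B(z^a-z).\tag{9}$$
Also $\mathbb E\|B(z^a-z)\|^2\le2\Delta_a^2\,\mathbb EW$. By (7) and Chebyshev's inequality,
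$$\mathbb E\,\mu\{|y^a|>\eta_a\}\lesssim\eta_a^{-2}(1+\Delta_a^2\zeta^{-2})\Psi\lesssim V_a.\tag{10}$$

**Step 2: splitting one increment.** We have $y^a-y^{a+1}=\Delta_a\sum_{t\in O_a}\xi_tB_{\star t}$.

Define an item $(t,\xi)$ with vector $\xi\Delta_aB_{\star t}$ and profile $i\mapsto B_{it}^2/64$. On input $i$, its generator picks $t$ with probability $B_{it}^2/64$, aborts with the remaining probability, and picks a uniform sign. Every such item has length at most $\ln2$.

Apply Lemma 5, with parameter $M_a$, to $\{(t,\xi_t):t\in O_a\}$. The partition of $O_a$ depends only on the profiles, so it is **independent of the signs**. Turn each group $C$ into the piece with vector $v_C\mathbf 1_{|v_C|>\eta_a}$. Let $\mathcal I_a$ be the resulting family. Let $I_a$ be the generator that runs the branching process and then performs this truncation.

Put $\Lambda=64\Delta_a^2/\eta_a^2=64^{a+1}$. If $|v_C(i)|>\eta_a$, then Cauchy–Schwarz gives $1\le|C|\Lambda\,q_C(i)$. So the piece has length at most $\operatorname{len}C+\ln(|C|\Lambda)$. Chebyshev's inequality over the signs bounds the expected volume of $\mathcal I_a$ by $\eta_a^{-2}\Delta_a^2\,\mathbb EW$. Using Lemma 5, (7) and (8), we obtain
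$$|\mathcal I_a|\le|O_a|,\qquad\mathbb E\operatorname{len}\mathcal I_a\lesssim(a+m)\rho_a,\qquad\mathbb E\operatorname{vol}\mathcal I_a\lesssim V_a.\tag{11}$$

Now condition on $J$ and $z^a$, and fix a row $i$. Let $C^*$ maximize $q_C(i)$, and put $Q=\sum_{C\ne C^*}q_C(i)$. Then
$$Q^2\le\sum_{C\ne C'}q_C(i)\,q_{C'}(i),$$
because $\sum_{C':C'\ne C}q_{C'}(i)\ge Q$ for each $C$. The fourth moment of a sum with independent signs is at most three times its squared variance. Hence
$$\sum_{C\ne C^*}\Pr\big[|v_C(i)|>\eta_a\big]+\Pr\Big[\Big|\sum_{C\ne C^*}v_C(i)\Big|>\eta_a\Big]\le6\Lambda^2Q^2.$$
If none of these events occurs, then
$$\big|(\operatorname{sum}\mathcal I_a)_i-(y^a_i-y^{a+1}_i)\big|\le2\eta_a.\tag{12}$$
Integrate over $i$ and use Lemma 5. The rows where (12) fails have expected measure at most $12\Lambda^2\,\mathbb E|O_a|/M_a\lesssim\theta^4\rho_a$.

**Step 3: adding the increments.** Let $\Gamma_a$ be the generator that Lemma 6 builds from $\Gamma_{a+1}$ and $I_a$, with parameter $M_a$ and
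$$F(t,t')=(t+t')\,\mathbf 1_{|t+t'|>6\eta_a}.$$
This recursion defines a procedure that terminates almost surely, because each descent tosses a coin.

Put $\mathcal F_a=\emptyset$ whenever $z^a=0$. For smaller $a$, let $\mathcal F_a$ be the family that Lemma 6 builds from $\mathcal F_{a+1}$ and $\mathcal I_a$. The number of pieces entering this step is at most $\sum_{a'\ge a}|O_{a'}|$, whose expectation is $O(\rho_a)$.

Let $\Omega_a$ be the set of rows where (12), or the identity of Lemma 6, fails at some level $a'\ge a$. Then $\mathbb E\mu(\Omega_a)\lesssim\theta^4\rho_a$. We claim that outside $\Omega_a$,
$$|\operatorname{sum}\mathcal F_a-y^a|\le12\eta_a,\qquad\text{and}\qquad\operatorname{sum}\mathcal F_a\ne0\ \Longrightarrow\ |y^a|>\eta_a.\tag{13}$$
This is trivial when $z^a=0$. Otherwise, by downward induction, the value before truncation is within $12\eta_{a+1}+2\eta_a=5\eta_a$ of $y^a$. Truncation at $6\eta_a$ gives both assertions.

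By (2), (10) and (13), we have $\mathbb E\operatorname{vol}\mathcal F_a\lesssim V_a$. By Lemma 6 and (11), level $a$ therefore adds at most
$$O\big((a+m)\rho_a+V_a/M_a\big)=O\big((a+m)\rho_a\big)$$
to the expected length. Summing over $a$ proves the three expectation bounds for $\mathcal F=\mathcal F_0$ and the generator $\Gamma_0$.

**Step 4: the error.** Row $i$ is irregular with probability at most $1/64$. The variance of $(B(z^0-z))_i$ is at most $128\theta^2$. So its absolute value exceeds $100\theta$ with probability less than $1/64$. By (9) and (13),
$$\delta_i\le\tfrac1{32}+\Pr[i\in\Omega_0]+\Pr[|e_i|>\theta].$$
The last two terms have integral $O(\theta^2\Psi)$, by (7) and the bound on $\Omega_0$. Markov's inequality finishes the proof. ∎

**Lemma 15.** There is a generator of pieces, determined by $m$, $\phi$ and a list $\omega_m$ of $O(m)$ independent volume samples, and a random family $\mathcal G_m$ of its pieces, such that
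$$\mathbb E|\mathcal G_m|\lesssim m\theta^{\gamma-2}\Psi,\qquad\mathbb E\operatorname{len}\mathcal G_m\lesssim m^2\theta^{\gamma-2}\Psi,\qquad\mathbb E\operatorname{vol}\mathcal G_m\lesssim m\theta^{-\kappa}\Psi,$$
$$\mathbb E\|\operatorname{sum}\mathcal G_m-\phi(y)\|^2\lesssim\theta^2\Psi.$$
Every piece of $\mathcal G_m$ takes values in $[0,3]$, and its support meets $S$ in measure at least $\theta^\kappa$.

*Proof.* Take $R=2R'+1$ independent copies of the construction in Lemma 14, where $R'=\lceil\kappa m\rceil$. Combine them by Lemma 6, with $M=\theta^{-\kappa}$ and $F_i=\phi_i\circ\operatorname{median}$. Then discard the pieces whose support meets $S$ in measure less than $\theta^\kappa$. The first three bounds follow from Lemmas 6 and 14. The number $r$ of input pieces satisfies $\mathbb Er/M\lesssim\theta^2\Psi$.

We have $\delta_i\le\mathbf 1_{|y_i|>\theta}+\Pr[(\operatorname{sum}\mathcal F)_i\ne0]$, so $\int\delta\lesssim\theta^{-\kappa}\Psi$. If $\delta_i\le1/16$, the median of the $R$ sums differs from $y_i$ by more than $113\theta$ with probability at most
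$$2^R\delta_i^{R'+1}\le2\cdot4^{-R'}\delta_i\le2\theta^{2\kappa}\delta_i.$$

Call a row *exceptional* in any of the following cases:

- the median has such an error there;
- the identity of Lemma 6 fails there;
- the row lies in $S$ and in the support of a discarded piece.

The exceptional rows have expected measure $O(\theta^2\Psi)$.

At a row that is not exceptional,
$$|(\operatorname{sum}\mathcal G_m)_i-\phi_i(y_i)|\le452\,\theta\,\mathbf 1_{|y_i|>1/2}.$$
This uses admissibility and $113\theta<1/2$. It also uses that, outside $S$, discarding nonnegative pieces only reduces the error. These rows contribute $O(\theta^2\Psi)$ to the squared norm.

At an exceptional row covered by $\nu$ pieces, the squared error is at most $9(1+\nu)^2\lesssim1+\nu(\nu-1)$. Since $\operatorname{ov}\mathcal G_m\le2r/M$, these rows also contribute $O(\theta^2\Psi)$ in expectation. ∎

**The distributions $\pi_i$.** Take the constructions of Lemma 15 independently for all $m\ge8$. Let $\mathcal G_7=\emptyset$, with a generator that always aborts. The conclusions of Lemma 15 also hold for $m=7$, because $\|\phi(y)\|^2\le9\Psi$.

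Let $\Xi_m$ call the generator of $\mathcal G_m$ or that of $\mathcal G_{m-1}$ with equal probability, negating the vector in the second case. A sample from $\pi_i$ is drawn as follows.

1. Choose $m\ge8$ with probability $2^{7-m}$.
2. Draw $\omega=(\omega_m,\omega_{m-1})$.
3. Run $\Xi_m^M$ on row $i$, with $M=2^{\kappa m}$. Output the vector of the result, or $0$ after an abort.

This procedure does not involve $y$. It uses $O(m)$ volume samples. The number of nested calls, and hence the largest level $a$ reached, has a geometric tail. Each call takes time polynomial in $n$, $m$ and $a$. The expected time is therefore polynomial.

**Chaining.** Fix $s$ and $m\ge8$, and write $f_m=\operatorname{sum}\mathcal G_m$. Apply Lemma 5, with $M=\theta^{-\kappa}$, to the items of $\Xi_m$ given by $\mathcal G_m$ and $\mathcal G_{m-1}$. Let $r$ be their number.

The groups satisfy $\sum_Cv_C=f_m-f_{m-1}$ and $|v_C|\le3q_C$. Lemmas 5 and 15 give
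$$\mathbb E\sum_C\|v_C\|^2\le\mathbb E\|f_m-f_{m-1}\|^2+\frac{18\,\mathbb Er}M\lesssim\theta^2\Psi\tag{14}$$
and $\mathbb E\sum_C\operatorname{len}C\lesssim m^2\theta^{\gamma-2}\Psi$.

Put $x_C=\langle s,v_C\rangle^2/\|v_C\|^2$. Let $\Phi_i^{m,\omega}$ be the expectation defining $\Phi_i(s)$, conditioned on $m$ and $\omega$. Then $\theta\,\mathbb E\Phi_i^{m,\omega}\le\Phi_i(s)$. The groups are distinct items, so the definition of length gives
$$\sum_Cq_C(i)\,e^{x_C-\operatorname{len}C}\le\Phi_i^{m,\omega}\qquad\text{for every }i.$$
Integrate over $S$. Every group has $\int_Sq_C\ge\theta^\kappa$, so
$$\theta^{\kappa}\sum_Ce^{x_C-\operatorname{len}C}\le\int_S\Phi^{m,\omega}.$$
Apply the inequality $t\le\ln K+e^t/K$ with $t=x_C-\operatorname{len}C$ and $K=\theta^{-\kappa-1}$. This gives
$$\mathbb E\sum_Cx_C\le\mathbb E\sum_C\operatorname{len}C+\mathbb Er\ln K+\int_S\Phi(s)\lesssim m^2\theta^{\gamma-2}\Big(\Psi+\int_S\Phi(s)\Big).\tag{15}$$
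By Cauchy–Schwarz, (14) and (15),
$$\mathbb E|\langle s,f_m-f_{m-1}\rangle|\le\mathbb E\sum_C\|v_C\|\sqrt{x_C}\lesssim m\,2^{-\gamma m/2}\Big(\Psi+\int_S\Phi(s)\Big).$$
Finally, $f_7=0$ and $\mathbb Ef_m\to\phi(y)$. Summing over $m\ge8$ proves Theorem 7. ∎

## C Proofs for Section 4

### C.1 Proof of Lemma 9

Condition on the samples of Step 3. Each $K_i$ is closed, convex and symmetric. So $g\mapsto\sigma$ is odd and $1$-Lipschitz, and (a) follows from (6).

Let $f(t)=e^{t^2/8}$. For $|v|\le1$ we have $\mathbb Ef(g\cdot v)<2$. Markov's inequality gives $\Pr[g\in K_i]\ge1-1/5000$. By Theorem 13 and $N\ge n/5$,
$$\Pr\Big[g\in\bigcap_iK_i\Big]\ge e^{-n/4000}\ge e^{-N/500}.$$
Theorem 12 now gives the required number of coordinates equal to $\pm1$, with probability $1-e^{-\Omega(n)}$.

It remains to pass from sample averages to expectations. Let $\bar f=\min\{f,n^2\}$, so that $f\le\bar f+f^2/n^2$. By (a),
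$$\mathbb E\sum_i\frac1{n^2}\,\mathbb E_{h\sim\pi_i}f(\sigma\cdot\hat h)^2\le\frac{\sqrt2}n.$$
So with probability $1-O(1/n)$, every term of this sum is at most $1$.

The function $\bar f$ is $n^3$-Lipschitz. Let $h_1,\dots,h_T$ be the samples from $\pi_i$, where $T=n^{11}$. Symmetrization and the contraction principle [LT91] give
$$\mathbb E\sup_{\sigma\in[-1,1]^N}\Big(\mathbb E_{h\sim\pi_i}\bar f(\sigma\cdot\hat h)-\frac1T\sum_{t=1}^T\bar f(\sigma\cdot\hat h_t)\Big)\le2n^3\sqrt{\frac NT}\le\frac2{n^2}.$$
The supremum is nonnegative, as $\sigma=0$ shows. By Markov's inequality and a union bound, it is at most $1$ for all $i$ with probability at least $1-2/n$.

On these two events, (3) and $\sigma\in K_i$ give $\Phi_i(\tilde s)\le10^4+2$ for every $i$. ∎
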